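\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsmath,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hO}{\widehat{O}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Fix}{\textnormal{\textsc{Fix}}}
\newcommand{\Prep}{\textnormal{\textsc{Prepare}}}

\title{Approximate Shortest Paths in Real-Weighted Directed Graphs\\ in $m\,\mathrm{poly}(\log\log n)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Recent single-source shortest path algorithms beat Dijkstra's algorithm on sparse graphs by keeping most vertices out of the global heap. For directed graphs with arbitrary non-negative real weights, they still spend at least $\sqrt{\log n}$ time per edge, and no better bound seems to be known for approximate distances.

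We compute $(1+\eps)$-approximate distances in $m\big((\log\log n)^{O(1)}+O(\log(1/\eps))\big)$ expected time. Weights are only compared and added, and the bound does not depend on the ratio between them. The difficulty is to find the order of magnitude of every distance without sorting the weights. We route vertices towards a few random centers, and let vertices whose routes meet share their comparisons. This yields all bottleneck distances in $m(\log\log n)^{O(1)}$ expected time, after which each weight can be rounded relative to its neighbors. The corresponding bound for exact distances remains open.
\end{abstract}

\section{Introduction}

In the single-source shortest path problem, we are given a graph with $n$ vertices, $m$ edges and non-negative real weights, and we ask for the distance $d(v)$ from a source $s$ to each vertex $v$. For decades the best bound was $O(m+n\log n)$ \cite{Dij59,FT87}. It was improved to $O(m\sqrt{\log n\log\log n})$ for undirected graphs by \cite{DMSY23}, and Yan \cite{Yan25} made that algorithm deterministic. Directed graphs have since reached the same bound \cite{DMMSY25,DMSY26}, and the current record for sparse directed graphs is $O(n\sqrt{\log n}(\log\log n)^{1/4})$ \cite{GZ26}. For undirected graphs, the factor $\sqrt{\log n}$ was recently removed \cite{GH26}. The natural question is whether directed graphs need it.

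If the weights are polynomially related, approximate distances are easy. We round each weight, using a binary search among the powers of two, and run Dijkstra's algorithm with an integer heap \cite{Tho00}. For arbitrary weights, however, finding their orders of magnitude is as hard as sorting them. We are not aware of any published algorithm in the comparison-addition model that beats the exact algorithms, even for a constant approximation factor. We show that the overhead per edge can be made exponentially smaller.

\begin{theorem}\label{thm:sssp}
Given a directed graph with non-negative real weights, a source $s$ and $0<\eps\le1$, a Las Vegas comparison-addition algorithm computes values $\hat d(v)$ with $d(v)\le\hat d(v)\le(1+\eps)d(v)$ for all $v$, in expected time
\[
m\big((\log\log n)^{O(1)}+O(\log(1/\eps))\big).
\]
Each $\hat d(v)$ is the length of a walk from $s$ to $v$.
\end{theorem}

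In particular, the time is $m(\log\log n)^{O(1)}$ even for $\eps=2^{-(\log\log n)^{O(1)}}$.

The order of magnitude of $d(v)$ is given by the \emph{bottleneck distance} $b(v)$, which is the minimum, over all paths from $s$ to $v$, of the largest weight on the path. These values are hard to avoid. If any two weights differ by a factor of more than $2n$, then a $2$-approximate shortest path is an optimal bottleneck path. The best published bound for computing them in sparse graphs is $O(m\sqrt{\log n})$ \cite{DLWX18}, so most of the proof goes into the following step.

\begin{theorem}\label{thm:ssbp}
In a directed graph, all bottleneck distances from $s$, and a tree of paths attaining them, can be computed in $m(\log\log n)^{O(1)}$ expected time, using only comparisons on the weights.
\end{theorem}

The idea is as follows. A binary search for one tentative value takes $\log n$ steps, so we want about $\log n$ vertices to take each step together. A vertex that reaches only a few unfinished vertices through light edges needs no search, because it can be evaluated at the very end (Section~\ref{sec:sweep}). Any other vertex is likely to reach a random center, and we maintain a forest of routes towards the centers (Section~\ref{sec:route}). Values whose routes meet are searched for together. The groups are repaired locally when they come apart, instead of being rebuilt (Section~\ref{sec:group}). Section~\ref{sec:approx} then derives Theorem~\ref{thm:sssp}.

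We do not obtain a faster algorithm for exact distances. Postponing a vertex to the end works because the bottleneck value sent along a heavy edge does not depend on the value at its tail. This fails for sums.

\subsection{Other Related Works}

\paragraph{Shortest Paths.} For undirected graphs with weight ratio $r$, \cite{PR05} takes $O(m\alpha(m,n)+n\log\log r)$ time. For arbitrary ratios, \cite{KR26} improved the $\log\log n$ factor of \cite{DMSY23}, and \cite{GH26} takes $O(m+n\log\log\log n)$ expected time. The latter relies on traversing short routes in both directions. For directed graphs with integer weights on the word RAM, \cite{Tho04} takes $O(m+n\log\log n)$ time. Reducing the range of the weights before rounding is a standard step in approximation algorithms, see e.g.\ \cite{KS92}. Our version cannot afford to sort, or even to multiply every weight by $n$.

\paragraph{Bottleneck Paths.} Almost linear bounds are known for a single target \cite{GT88,CKTZZ16}. The closest work to ours is \cite{DLWX18}. We take three ideas from it: random thresholds, turning heavy edges into initial values, and sharing comparisons within pieces of a tree. Postponing vertices that reach few others appears in \cite{DMMSY25}, and balls that grow until they meet a center appear in \cite{DMSY23,Yan25}.

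\paragraph{Dynamic Graphs.} Section~\ref{sec:route} is a local version of the decremental algorithms of \cite{BPW19,BPW20}. They combine Even--Shiloach trees \cite{ES81} with layers of separators, and the latter uses balls of random radius as in \cite{Bar96}. The analysis in Section~\ref{sec:group} adapts the heavy-light argument of \cite{ST83}.

\section{Sweeping the Thresholds}\label{sec:sweep}

\paragraph{Model.} Each comparison or addition of weights takes unit time. All other data are stored in words of $\Theta(\log n)$ bits on a RAM. We assume that the input graph is simple and that every vertex is reachable from $s$. Logarithms are binary, and $\hO(\cdot)$ hides factors of $(\log\log n)^{O(1)}$.

\paragraph{Constant-Degree Graph.} For Theorem~\ref{thm:ssbp}, we replace each vertex by a cycle and add a new source with one outgoing edge. The new edges are lighter than all original edges, and ties are broken by index. So in Sections~\ref{sec:sweep}--\ref{sec:group}, all weights $w(e)$ are distinct, all in-degrees and out-degrees are at most $2$, and $n$ denotes the new number of vertices, which is $O(m)$. We set $b(s)=-\infty$ and $K=\lceil3\log^2n\rceil$.

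\paragraph{Windows.} We sample each weight with probability $1/\log n$ and sort the sample, in $O(n)$ expected time. The sample divides the line into intervals, which we use as the leaves of a balanced binary tree. Each tree node corresponds to an interval $W=(A,B]$, called a \emph{window}. With probability at least $1-1/n$, every leaf contains at most $K$ weights.

We visit the windows in preorder, left child first. All the work for a window is done before its children are visited. Throughout, $W=(A,B]$ denotes the current window. A weight is \emph{light} if it is at most $B$, and \emph{heavy} otherwise.

\paragraph{Cuts and Batches.} Initially, $s$ is \emph{removed}, its outgoing edge is \emph{cut}, and all other vertices are \emph{live}. For a live vertex $v$ with $b(v)\le B$, we allow two operations.
\begin{itemize}
\item Cut a heavy edge leaving $v$.
\item Remove the \emph{batch} of $v$, which consists of all vertices reachable from $v$ through light edges and live vertices. All heavy edges with tails in the batch are cut.
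\end{itemize}
Every cut edge $e=(u,v)$ satisfies $b(u)<w(e)$, and hence $b(v)\le w(e)$. An uncut edge with a removed tail has a removed head.

A \emph{seed} is a cut edge with a live head. When the current window is a leaf, we repeatedly take a light seed and remove the batch of its head, until no light seed remains. Any execution that follows these rules is called a \emph{sweep}.

\begin{lemma}\label{lem:sweep}
During a sweep, every live vertex $v$ has $b(v)>A$. If an already visited window contains $b(v)$, then it contains the current window. In particular, no light edge leaving a live vertex is cut. At the end, all vertices are removed.
\end{lemma}

\begin{proof}
Consider the last cut edge on an optimal path to a live vertex $v$. All vertices after it are live, so it is a seed of weight at most $b(v)$. Therefore, when a leaf is finished, $b(v)$ lies to the right of that leaf. This gives the first and last claims. A visited window containing $b(v)$ thus has an unfinished leaf, so it contains the current window. Finally, a cut edge leaving $v$ was heavy in such a window, so it is still heavy.
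\end{proof}

\begin{lemma}\label{lem:finish}
Suppose that every batch removed in a non-leaf window has at most $K$ vertices. After the sweep, all bottleneck distances and a tree attaining them can be computed in $O(n\log\log n)$ expected time.
\end{lemma}

\begin{proof}
We process the batches in reverse order of removal. Consider an edge $e=(u,v)$ entering the current batch. If $e$ is cut, then $\max\{b(u),w(e)\}=w(e)$. Otherwise $u$ was removed after $v$, so $b(u)$ is already known. We can therefore run the bottleneck version of Dijkstra's algorithm inside the batch, starting from the values $\max\{b(u),w(e)\}$.

We store equal keys together in a balanced search tree. For a batch removed at a leaf, all its values lie in that leaf, so we ignore larger keys. The search tree then has size at most $K$, except in an event of probability at most $1/n$, in which the total time is $O(n\log n)$.

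The parent of $v$ is the tail of the edge that determined its value. It either has a smaller value, or has the same value and was finalized earlier. So the parents form a tree.
\end{proof}

It remains to perform a sweep without locating every seed in the tree of windows.

\section{Routing to Centers}\label{sec:route}

We maintain a rooted forest $F$. To distinguish it from the graph, we call its elements \emph{nodes} and \emph{pointers}. A pointer goes from a child to its parent and has a weight. The \emph{route} of a node is its path to the root.

Each seed $e$ is a node with no children, and has value $\val(e)=w(e)$. Every other node is a copy of a live vertex $v$ and has value $b(v)$, which the algorithm does not know. Some copies are \emph{sinks}, and never have an outgoing pointer. Every pointer $x\to y$ of weight $\omega$ will satisfy
\begin{equation}\label{eq:value}
\val(y)\le\max\{\val(x),\omega\}.
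\end{equation}
A node is \emph{certified} if a light seed reaches it through light pointers. By \eqref{eq:value} and Lemma~\ref{lem:sweep}, the value of a certified node lies in $W$. A certified node is \emph{stuck} if it is not a sink and has no light outgoing pointer.

\begin{theorem}\label{thm:route}
Such a forest can be maintained during a sweep whose only operations in non-leaf windows are calls to a procedure $\Fix(x)$ on stuck nodes $x$. For any adaptive choice of these calls, the following hold.
\begin{enumerate}
\item Only $\hO(n)$ nodes are ever created, and each has at most $\Delta=\hO(1)$ children.
\item The number of calls plus the number of changes to $F$ is $\hO(n)$, and the expected total time is $\hO(n)$.
\item The expected number of sinks ever created is $\hO(n/\log n)$.
\item Every batch removed by $\Fix$ has at most $K$ vertices.
\end{enumerate}
\end{theorem}

A single call need not give $x$ a light pointer. We will only use the bound on the number of calls.

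The sinks are mostly random centers. If the graph were acyclic, a vertex could point along any light edge, and be removed once it had none. To deal with cycles, we maintain heights as in an Even--Shiloach tree, but only up to $O(\log\log n)$. A vertex that reaches this height is far from all centers, so a ball around it is small. We compute the strong components of that ball, and start again in a new layer, in which only edges leaving balls have positive length. The radii double until every vertex that can reach a center is close to one.

\subsection{Layers and Clusters}

Let $\tau=\lceil\log(K\log n)\rceil$ and $D=4\tau$. There are \emph{stages} $i=0,\dots,\lceil\log K\rceil$, each consisting of $\tau$ consecutive \emph{layers}. We number the layers $1,\dots,L$, so $L=\hO(1)$. Independently of the windows, each vertex is made a \emph{sampled center} with probability $1/\log n$. Other vertices may become centers later. A live center $v$ has a sink $(v,0)$.

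\paragraph{Clusters.} Each layer has a family of disjoint \emph{clusters}, which is initially empty. Each cluster has at most $K$ vertices. A live vertex $v$ in a cluster of layer $j$ has a node $(v,j)$. For $u$ and $v$ clustered in layer $j$, let $c_j(u,v)=1$ if the cluster of $u$ was created strictly before that of $v$, and let $c_j(u,v)=0$ otherwise.

For $u,v$ in a cluster $X$, let $\gamma(u,v)$ be the least $t$ such that $u$ and $v$ are strongly connected by the edges inside $X$ of weight at most $t$. It may be $+\infty$, and $\gamma(v,v)=-\infty$. The strong components for all $t$ form a tree, which Tarjan's algorithm \cite{Tar83} computes in $O(|X|\log|X|)$ time. We add a root for $t=\infty$, and evaluate $\gamma$ by lowest common ancestor queries.

For a component formed at $t$, the edges of weight less than $t$ between its children form an acyclic graph, and we sort the children topologically. This orders $X$ so that, for every $t$, the strong components are intervals and the edges of weight at most $t$ between different components go forward.

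\paragraph{Parts.} The live vertices of a cluster are partitioned into \emph{parts}, each kept in the above order. Each part has a height in $\{0,\dots,D\}$, and $h_j(v)$ denotes the height of the part of $v$ in layer $j$. A new cluster is a single part of height $0$. Each part keeps a list of the \emph{unscanned} edges with tails in it. Initially all these edges are unscanned, and the marks are separate for each layer.

Within a part, each node may point to the next one. The last node may have an \emph{exit pointer}, which uses one unscanned edge. There are two operations on a part.
\begin{itemize}
\item \emph{Split} off a contiguous subset. Both pieces keep the height. We delete the exit pointer and the pointers between the pieces. All edges between the pieces become unscanned.
\item \emph{Raise} the height by one. We delete all pointers into the nodes of the part. All edges with tails in the part become unscanned.
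\end{itemize}
When a vertex is removed, we delete its nodes, the seeds entering it, all pointers incident to these, and the exit pointers of its parts.

\paragraph{Levels.} A vertex $v$ is \emph{exhausted} in layer $j$ if $h_j(v)=D$. The \emph{level} $\ell(v)$ is $0$ for a center. Otherwise it is the first layer in which $v$ is not exhausted, or $L+1$ if there is none. A vertex is \emph{ready} if it is a center or is clustered in layer $\ell(v)$. For a live vertex $v$ with $b(v)\le B$ that is not ready, $\Prep(v)$ works as follows.
\begin{itemize}
\item Suppose that $j=\ell(v)\le L$ belongs to stage $i$. We grow a ball from $v$ by breadth-first search, using light edges and live non-center vertices that are unclustered in layer $j$. After completing each depth, including depth $0$, we toss a fresh coin and stop with probability $2^{-i}$. We also stop if the ball cannot grow. The ball then becomes a cluster. However, if a completed depth brings its size above $K$, the call \emph{fails}, and its at most $3K$ vertices become centers instead.
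\item Suppose that $\ell(v)=L+1$. We explore the batch of $v$. If we meet a sampled center or more than $K$ vertices, the call \emph{fails} and $v$ becomes a center. Otherwise we remove the batch.
\end{itemize}

Let $u$ be clustered in layer $j$ and let $u'$ be ready. The edge $(u,u')$ is \emph{admissible} in layer $j$ if either $\ell(u')<j$, or $\ell(u')=j$, the two vertices are in different parts, and
\[
h_j(u')+c_j(u,u')\le h_j(u).
\]
The procedure $\Fix$ is given in Algorithm~\ref{alg:fix}.

\begin{algorithm}[ht]
\caption{$\Fix(x)$}\label{alg:fix}
\begin{algorithmic}[1]
\If{$x$ is a seed with head $v$}
  \State If $v$ is ready, point $x$ to $(v,\ell(v))$ with weight $w(x)$. Otherwise call $\Prep(v)$.
  \State \Return
\EndIf
\State Let $x=(v,j)$, let $P$ be its part, and let $C=\{u\in P:\gamma(u,v)\le B\}$.
\If{$C\ne P$} split off $C$.
\ElsIf{$v$ has a successor $v'$ in $P$} point $x$ to $(v',j)$ with weight $\gamma(v,v')$.
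\ElsIf{$P$ has no unscanned edge} raise $P$.
\Else
  \State Take an unscanned edge $e=(u,u')$, using that of the exit pointer if there is one.
  \If{$e$ is heavy} cut $e$ if it is uncut, mark it scanned, and delete any exit pointer.
  \ElsIf{$u'$ is removed} mark $e$ scanned.
  \ElsIf{$u'$ is not ready} call $\Prep(u')$.
  \ElsIf{$e$ is admissible} point $x$ to $(u',\ell(u'))$ with weight $\max\{\gamma(v,u),w(e)\}$.
  \Else{} mark $e$ scanned.
  \EndIf
\EndIf
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

\begin{lemma}\label{lem:forest}
The procedure $\Fix$ obeys the rules of a sweep. The pointers satisfy \eqref{eq:value} and form a forest in which each node has at most $\Delta=2L+3$ children. Moreover, suppose that $(u,u')$ is scanned in layer $j$, is uncut, and has live endpoints that do not share a part of this layer. Then $u'$ is clustered in layer $j$ and
\begin{equation}\label{eq:scan}
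h_j(u)<h_j(u')+c_j(u,u').
\end{equation}
\end{lemma}

\begin{proof}
Inequality \eqref{eq:value} follows from the definitions of the pointer weights. If $C=P$, then every $u\in P$ has $b(u)\le B$. So the cuts and the calls to $\Prep$ are allowed. A part of height $D$ has no incoming pointers and never receives one, so it is never raised again. A node has at most one child from its own part. For each of at most two incoming edges, it also has at most one seed and one exit pointer per layer.

For acyclicity, consider two live vertices in different parts of one cluster. When they were separated, one of them was in $C$ and so had its value in the window current at that time. By Lemma~\ref{lem:sweep}, their $\gamma$-value is still heavy. Hence an exit pointer that stays in its cluster uses a light edge between different strong components, and it goes forward in the order of the cluster. Every pointer between copies therefore lexicographically decreases the tuple
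\[
(\text{layer},\ \text{height},\ \text{creation time of the cluster},\ -\text{position in the cluster}).
\]
This persists, because a raise deletes all pointers into the part.

For \eqref{eq:scan}, the edge was last marked because it was not admissible. Its endpoints did not share a part then, since a later split would have made it unscanned. So either $\ell(u')=j$ and \eqref{eq:scan} held, or $\ell(u')>j$ and $h_j(u')=D>h_j(u)$. Since then, $h_j(u)$ has not changed and $h_j(u')$ has not decreased.
\end{proof}

We next show that failures are rare. Let $G_W$ be the graph on the vertices $v$ with $b(v)\in W$, with all edges between them that are light in $W$. It depends only on the input and on $W$. Every search made by $\Prep$ stays inside $G_W$.

Let $\rho_W(v)$ be the least number of edges on a path in $G_W$ from $v$ to a sampled center, or $\infty$ if there is no such path. Let $R_i=2\tau\cdot2^i$. A vertex $v$ is \emph{bad for stage $i$} if, at some moment in a non-leaf window $W\ni b(v)$ with $\rho_W(v)\le R_i$, it is live and exhausted in all layers of stage $i$.

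\begin{lemma}\label{lem:bad}
Fix the windows and the sampled centers. Then $v$ is bad for stage $i$ with probability at most $2^{-\tau}$.
\end{lemma}

\begin{proof}
Let $W^*$ be the deepest non-leaf window containing $b(v)$ with $\rho_{W^*}(v)\le R_i$. If there is none, there is nothing to prove. Fix a path $v=v_0,\dots,v_t$ in $G_{W^*}$ to a sampled center, with $t\le R_i$. This choice does not depend on the coins. We consider the execution up to the end of the work in $W^*$.

Every window visited in this period either contains $W^*$ or lies to its left. A window to the left does not remove, cluster or raise any $v_a$, or cut any of its outgoing edges. In a window containing $W^*$, all path edges are light, so they are not cut. The first batch containing a path vertex would also contain $v_t$, and $\Prep$ never removes a sampled center. So the whole path stays live and uncut.

Fix a layer $j$ of stage $i$. A vertex joins at most one ball in this layer. Call it \emph{stopped} if the coin tossed right after its depth was completed told us to stop. Let $N_a$ be the number of stopped vertices among $v_a,\dots,v_{t-1}$ at the end of the period.

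Suppose that $c_j(v_a,v_{a+1})=1$. When the cluster of $v_a$ was grown, the edge was light and $v_{a+1}$ was live, unclustered and not a center. So $v_a$ is stopped.

We claim that $h_j(v_a)\le N_a$ whenever $v_a$ is clustered. Suppose that a part of height $h$ is raised, and let $v_a$ be the last path vertex in it. Then $a<t$, since sampled centers are never clustered, and the edge $(v_a,v_{a+1})$ is scanned. By \eqref{eq:scan} and induction,
\[
h+1\le h_j(v_{a+1})+c_j(v_a,v_{a+1})\le N_a.
\]
Earlier path vertices in the part have at least this count, which proves the claim.

Let $Y_j$ denote $N_0$ for layer $j$. If $v$ is bad, then $Y_j\ge D$ in all $\tau$ layers of the stage. Choose one path vertex for each of these layers. The chosen vertices have distinct coins, and each coin is identified before it is tossed. So they are all stopped with probability at most $2^{-i\tau}$, however the calls are scheduled. Summing over all choices gives
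\[
\E\Big[\prod_jY_j\Big]\le(R_i2^{-i})^\tau=(D/2)^\tau.
\]
The lemma follows from Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:route}]
Claims 1 and 4 follow from the construction and Lemma~\ref{lem:forest}.

There are $O(n\log n)$ pairs $(W,v)$ with $b(v)\in W$. A fixed set of $K$ vertices contains no sampled center with probability at most $n^{-3}$. So with probability $1-O(1/n)$, for every pair, at most $K$ vertices of $G_W$ are at hop distance less than $\rho_W(v)$ from $v$. In particular, $\rho_W(v)$ is at most $K$ or infinite. We assume this event. Its complement contributes only $O(1)$ centers and $O(K)$ time for failures in expectation.

Consider a call $\Prep(v)$ in a layer of stage $i$. For $i=0$, it cannot fail. For $i\ge1$, the vertex $v$ is exhausted throughout stage $i-1$, so either it is bad for that stage or $\rho_W(v)>R_{i-1}$. In the second case, a failure requires the search to pass depth $R_{i-1}$, which has probability at most $(1-2^{-i})^{R_{i-1}}\le e^{-\tau}$. For a call at level $L+1$, the last stage has $R_i\ge K$. So either $v$ is bad for that stage, or $\rho_W(v)=\infty$ and the call succeeds.

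There is at most one call for each vertex and level. Hence the expected number of failures is at most $2n(L+1)2^{-\tau}=\hO(n/(K\log n))$. Each takes $O(K)$ time and creates $O(K)$ centers. This proves claim 3.

For claim 2, the successful calls to $\Prep$ take $\hO(n)$ time in total. In each layer, a vertex takes part in at most $D$ raises. We keep parts in balanced search trees, and perform a split by examining only the smaller piece and its incident edges. A vertex is in the smaller piece at most $\log K$ times per layer. So there are $\hO(n)$ splits, raises, changes of marks and pointer deletions, and they take $\hO(n)$ time. Every other call to $\Fix$ creates a pointer at a node that has none. The number of these is at most the number of nodes plus the number of deletions.
\end{proof}

\section{Grouping the Seeds}\label{sec:group}

We now choose the calls to $\Fix$. Ideally, all seeds in one tree of $F$ would be represented by the lightest one. However, these trees can be huge, and a dynamic tree operation on them would cost $\log n$. We therefore work with small pieces of $F$.

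\subsection{Groups and Runs}

Each pointer is either \emph{joined} or \emph{unjoined}, and new pointers are unjoined. A \emph{group} is a component formed by joined pointers. Groups have at most $K$ nodes, or temporarily at most $2K$. Within a group, a node counts as being below itself.

We store groups in top trees \cite{AHLT05}. They support links, cuts, maxima over paths and over whole trees, sizes, level ancestors and centroids (medians) in $O(\log K)$ time. A query on a subtree is made by cutting it off temporarily. With binary search along routes, each step below takes $\hO(1)$ time.

The current window and the unvisited right siblings of it and of its ancestors are called \emph{pending}. These $O(\log n)$ windows partition the values above $A$, and each has a \emph{bucket}. A group containing a seed is stored in the bucket of its lightest seed. We find this bucket by binary search in $O(\log\log n)$ time whenever the group changes.

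At a leaf, the bucket supplies the light seeds required by the sweep. On entering a non-leaf window, we mark all groups in its bucket \emph{awake}. While the bucket has an awake group, we perform a \emph{run} on it (Algorithm~\ref{alg:run}). A call to $\Fix$ wakes the groups left by that run, other than evicted ones, and all groups whose nodes or outgoing pointers it changes. When every group in the bucket is \emph{resting}, we distribute the groups between the two children, with one comparison each.

The parameter in the algorithm is $T=\lceil c\Delta\log K\rceil$, for a sufficiently large constant $c$.

\begin{algorithm}[ht]
\caption{A run on a group with lightest seed $\sigma$}\label{alg:run}
\begin{algorithmic}[1]
\Loop
  \State Let $z$ be the root of the group of $\sigma$.
  \If{the route from $\sigma$ to $z$ has a stuck node} call $\Fix$ on it and \Return
  \EndIf
  \If{$z$ is a sink, or its pointer was joined $T$ times in this window} rest and \Return
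  \EndIf
  \State Join the pointer of $z$.
  \While{the group of $\sigma$ has more than $K$ nodes}
    \If{some leaf of the group is not a light seed}
      \State Follow its route to the first node $y$ with a light seed $\sigma'$ below it.
      \State Let $x\to y$ be the last pointer followed.
      \If{the route from $\sigma'$ to $y$ is light}
        \State Unjoin $x\to y$ and \textbf{continue}. \Comment{an \emph{eviction}}
      \EndIf
    \ElsIf{the group has a heavy pointer} let $\sigma'$ be a seed below it.
    \Else{} divide the group into large pieces, let them rest, and \Return \label{line:divide}
    \EndIf
    \State Unjoin the pointer of $z$, call $\Fix$ on the first stuck node on the route of $\sigma'$, and \Return
  \EndWhile
\EndLoop
\end{algorithmic}
\end{algorithm}

In line~\ref{line:divide}, all nodes of the group are certified. While it has more than $K$ nodes, we find a centroid and detach the largest component adjacent to it. This unjoins at most $\Delta+1$ pointers, and each resulting piece has between $K/(\Delta+1)$ and $K$ nodes.

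\subsection{Analysis}

Let $M$ be the number of nodes ever created and $S$ the number of sinks. Let $U$ be the number of calls to $\Fix$ plus the number of changes to $F$. Let $J$ be the number of joins. Let $Q$ be the number of groups distributed to children, summed over all non-leaf windows.

\begin{lemma}\label{lem:rest}
There are $O(U+Q)$ runs, and $Q\le J/T+\hO(M+S\log n)$.
\end{lemma}

\begin{proof}
An evicted group has no light seed, and the head $y$ of its root pointer is certified. So this pointer is deleted before the sweep leaves the interval $W$. Hence an evicted group is changed, or absorbed by another run, before its bucket is reached. Every run can therefore be charged to a call to $\Fix$, a change to $F$, or the distribution of a group, each of which is charged $O(1)$ times.

A group distributed in $W$ is of one of three kinds. Its root is a sink with value in $W$, or its root pointer was joined $T$ times in $W$, or it has at least $K/(\Delta+1)$ nodes with values in $W$. Groups are disjoint, and each value lies in $O(\log n)$ windows. The bound on $Q$ follows.
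\end{proof}

To bound $J$, we classify pointers using the true values. This is done only in the analysis. A pointer is \emph{internal} if the values of its endpoints lie in the same pending window. Once it stops being internal, it never becomes internal again. Let $F^\circ$ be the forest of internal pointers, joined or not, and let $|x|$ be the size of the subtree of $x$ in $F^\circ$. An internal pointer $x\to y$ is
\begin{itemize}
\item \emph{branching}, if $|x|\ge K$ and $|x'|\ge K$ for another child $x'$ of $y$ in $F^\circ$;
\item \emph{major}, if it is not branching and $|x|>|x'|$ for all other children $x'$ of $y$ in $F^\circ$;
\item \emph{minor}, otherwise.
\end{itemize}
All siblings of a major pointer are minor.

\begin{lemma}\label{lem:types}
A route in $F^\circ$ has $O(\log K)$ minor pointers. A pending window containing the values of $M'$ nodes has at most $2M'/K$ branching pointers. Inserting or deleting a pointer in $F^\circ$ changes the types of $O(\Delta\log K)$ pointers.
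\end{lemma}

\begin{proof}
A minor pointer $x\to y$ has $|x|<K$ and $|y|\ge2|x|$, which gives the first claim. The nodes of size at least $K$ in the window form a forest with at most $M'/K$ leaves, which gives the second.

For the last claim, start from the forest without the pointer. Inserting it increases sizes only along the route of its head. If a pointer $x\to y$ on this route is major or branching, then increasing $|x|$ changes the type of no pointer into $y$. So types change only at the head and at $O(\log K)$ other nodes.
\end{proof}

\begin{lemma}\label{lem:joins}
$J\le O(\Delta\log K)\cdot Q+\hO(U+M)$, where the constant in the first term does not depend on $c$.
\end{lemma}

\begin{proof}
Call a node \emph{fed} if some seed reaches it through joined internal pointers. Let $\Phi$ be the number of major pointers that are unjoined, or that have an unfed tail and a fed head. Initially $\Phi=0$.

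Suppose that a pointer is deleted, is unjoined, or stops being internal. The nodes that stop being fed are consecutive on one route. So, apart from changes of type, $\Phi$ grows by at most $2$. A new pointer is unjoined and feeds nothing. Each pointer stops being internal at most once. By Lemma~\ref{lem:types}, all changes to $F$ and to the pending windows therefore cause $O(U\Delta\log K)$ changes of type, and add $O(U\Delta\log K)$ to $\Phi$.

Now consider a run, up to its possible call to $\Fix$. The forest $F^\circ$ does not change during this time. Each pointer that is joined lies on the route of $\sigma$ in $F^\circ$ and has a fed tail.

An eviction of $x\to y$ changes neither $\Phi$ nor the set of fed nodes. This is clear if the pointer is not internal. Otherwise $\val(x)\in W$, and $x$ is unfed because there is no light seed below it in its group. The node $y$ is fed by $\sigma'$. So the pointer, if major, was already counted.

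Joining a major pointer removes it from the count. A join may also feed new nodes $y$ on the route of $\sigma$. This adds a major pointer into $y$ to the count only if the route enters $y$ through a minor pointer. Each node becomes fed at most once in the run, so these additions total $O(\log K)$. The last step of the run unjoins $O(\Delta)$ pointers and adds $O(\Delta)$ to $\Phi$. The run also joins only $O(\log K)$ minor pointers.

Since $\Phi\ge0$, the number of major and minor joins is $O((U+Q)\Delta\log K)$.

A pointer that is branching when it is joined in $W$ was either branching when $W$ was entered, or was created or changed its type during $W$. It is joined at most $T$ times in $W$. By Lemma~\ref{lem:types}, the number of branching joins is at most
\[
T\cdot O\big(M\log n/K+U\Delta\log K\big)=\hO(M+U).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ssbp}]
The work in each window terminates, because the number of calls to $\Fix$ is bounded and each pointer is joined at most $T$ times. For large enough $c$, Lemmas~\ref{lem:rest} and~\ref{lem:joins} give
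\[
Q\le Q/2+\hO(U+M+S\log n).
\]
So $Q$ and $J$ are $\hO(U+M+S\log n)$, which is $\hO(n)$ in expectation by Theorem~\ref{thm:route}. Each unjoining undoes an earlier join. Hence maintaining the groups and visiting the windows takes $\hO(n+U+Q+J)$ time. Lemma~\ref{lem:finish} completes the algorithm. Its correctness does not depend on the random choices.
\end{proof}

\section{Approximating Single-Source Shortest Paths}\label{sec:approx}

We return to the input graph. Let $\beta=\lceil\log(1/\eps)\rceil+4$ and $\delta=2^{-\beta}$. If $\beta>\log n$, Dijkstra's algorithm is fast enough, so we assume that $\beta\le\log n$. A weight can be multiplied by $2^j$ with $j$ additions.

We merge all vertices at distance $0$ into $s$, and apply Theorem~\ref{thm:ssbp}. Let $a(v)$ be the length of the path to $v$ in the resulting tree. With $b(s)=a(s)=0$, we have $b(v)\le d(v)\le a(v)$ for all $v$, and $b(v)>0$ for $v\ne s$.

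\subsection{Splitting by Scale}

We discard all edges entering $s$, and every edge $e=(u,v)$ with $\max\{b(u),w(e)\}>a(v)$. Such an edge lies neither on a shortest path nor on the tree. A remaining edge is \emph{initial} if $a(u)\le\delta w(e)$, and \emph{inner} otherwise. All remaining edges leaving $s$ are initial.

Consider a weakly connected component $C$ of the inner edges on the vertices other than $s$. Let $G_C$ consist of $s$, $C$ and the $t\ge|C|$ remaining edges with heads in $C$, where the tail of each initial edge is moved to $s$.

Taking the suffix of a shortest path from its last initial edge shows that the distance to $v\in C$ in $G_C$ is at most $d(v)$. Conversely, consider a path of length $l$ from $s$ in $G_C$. We prepend the tree path to the original tail of its first edge. This gives a walk in the input graph of length at most $(1+\delta)l$, and does not change the largest weight. In particular, every vertex $x$ on the path has $b(x)\le l$.

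So we can solve each component separately. The next lemma shows that a component spans only $O(\beta)$ binary scales per vertex.

\begin{lemma}\label{lem:range}
Every $v\in C$ has $a(v)\le2t\,b(v)$. The $b$-values of the endpoints of an inner edge differ by a factor of at most $2t/\delta$. Moreover,
\[
\max_{v\in C}a(v)\le2^{(\beta+2)t}\min_{v\in C}b(v).
\]
\end{lemma}

\begin{proof}
Let $x_1\le\dots\le x_k$ be the positive weights of the tree edges with heads in $C$. Let $s_i=x_1+\dots+x_i$ and $I_i=[x_i,2s_i/\delta]$.

The suffix of the tree path to $v$ from its last initial edge consists of tree edges with heads in $C$. It contains an edge of weight $b(v)$, and accounts for at least half of $a(v)$. Let $i$ be the last index with $x_i=b(v)$. Then $a(v)\le2s_i\le2t\,b(v)$, and $[b(v),a(v)/\delta]\subseteq I_i$.

An inner edge $e=(u,v)$ satisfies
\[
b(u)\le a(v)\qquad\text{and}\qquad b(v)\le\max\{b(u),w(e)\}\le a(u)/\delta.
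\]
This proves the second claim. It also shows that the intervals $[b(v),a(v)/\delta]$ of adjacent vertices intersect, so their union over $C$ is an interval.

With $s_0=0$, the part of $I_i$ not covered by earlier intervals lies in $[\max\{x_i,s_{i-1}\},2s_i/\delta]$. The ratio of these endpoints is at most $4/\delta$. So on a logarithmic scale, $\bigcup_iI_i$ has measure at most $(\beta+2)t$, which proves the last claim.
\end{proof}

\subsection{Rounding}

Let $z=\beta+\lceil\log t\rceil$ and $b_0=\min_{v\in C}b(v)$. Let $g$ be the smallest weight in $G_C$ with $2^zg\ge b_0$, so $0<g\le b_0$. We find $g$ by binary search with linear-time median selection, in $O(t+z\log t)=O(t\beta)$ time. We then compute the grid $g,2g,4g,\dots$ until it passes $\max_{v\in C}a(v)$. By Lemma~\ref{lem:range}, it has $O(t\beta)$ entries.

For each $v\in C$, we find the index $i_v$ with $g2^{i_v}\le b(v)<g2^{i_v+1}$. We do this along an undirected spanning tree of the inner edges. The indices of adjacent vertices differ by $O(z)$, so each vertex after the first takes $O(\log\log n)$ time.

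Now consider an edge $e$ with head $v$.
\begin{itemize}
\item If $w(e)<g2^{\max\{0,i_v-z\}}$, we round its weight to $0$. By the choice of $g$ and $i_v$, we have $w(e)<2^{-z}b(v)\le\delta b(v)/t$.
\item Otherwise, since $w(e)\le a(v)\le2t\,b(v)$, a binary search among $O(z)$ entries finds $i$ with $g2^i\le w(e)<g2^{i+1}$. With $O(\beta)$ additions and comparisons, we compute the integer $q=\lfloor2^\beta w(e)/(g2^i)\rfloor$ bit by bit. We round the weight down to $qg2^{i-\beta}$, losing at most $\delta w(e)$.
\end{itemize}
A simple path from $s$ of length $l$ has at most $t$ edges, and all its vertices have $b$-value at most $l$. So its rounded length lies between $(1-2\delta)l$ and $l$.

\begin{proof}[Proof of Theorem~\ref{thm:sssp}]
In units of $g2^{-\beta}$, the rounded weights are floating-point numbers of $O(\log n)$ bits. We run Dijkstra's algorithm on $G_C$, rounding each sum down to $z+1$ significant bits. Rounded addition is monotone and never decreases a label. So the algorithm finds, for each $v$, a simple path with the smallest floating-point length.

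Each addition loses at most a fraction $2^{-z}\le\delta/t$. Hence the true length $l$ of the chosen path in $G_C$ satisfies
\[
(1-\delta)(1-2\delta)\,l\le d(v).
\]
We output the length $\hat d(v)$ of the corresponding walk in the input graph. This takes one addition per vertex, and
\[
d(v)\le\hat d(v)\le\frac{1+\delta}{1-3\delta}\,d(v)\le(1+\eps)d(v).
\]

The labels can be compared as integers of $O(\log n)$ bits, so each heap operation takes $O(\log\log n)$ expected time \cite{Tho00}. The component therefore takes $O(t(\beta+\log\log n))$ expected time. Summing over all components and adding the time of Theorem~\ref{thm:ssbp} proves the theorem.
\end{proof}

\end{document}
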